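\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\tv}{\mathfrak t}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{conj}[prop]{Conjecture}

\begin{document}

\title[Flying wings as singularity models]{Flying wings are singularity models of the Ricci flow on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

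\begin{abstract}
In this paper, we ask which positively curved steady gradient Ricci solitons appear at finite time singularities of the Ricci flow on closed manifolds. For every $n\ge6$ and every acute angle $\theta$, we construct a Ricci flow on a closed $n$-manifold whose blow-up limit at the points of maximal scalar curvature is a flying wing of angle $\theta$. This is a steady gradient Ricci soliton with positive curvature operator whose asymptotic cone is a sector. As an application, in each such dimension there is a continuum of positively curved steady \emph{singularity models} whose scalar curvature does not decay at infinity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Hamilton \cite{H3}, a Type II blow-up limit of the Ricci flow which is eternal, has positive curvature operator and attains its maximal scalar curvature is a \emph{steady} gradient Ricci soliton. Much less is known about which steady solitons actually occur. The Bryant soliton occurs on closed manifolds, by the works of Gu and Zhu \cite{GZ} and of Angenent, Isenberg and Knopf \cite{AIK}. In dimension $3$, no other steady soliton does, by Brendle's theorem \cite{Br}.

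Hamilton predicted a second kind of positively curved steady soliton, the flying wing, and Lai \cite{Lai} constructed it in dimension $3$. These wings are collapsed, so Perelman's no local collapsing theorem \cite{Pe} excludes them from the singularities of closed flows. In higher dimensions this obstruction disappears: noncollapsed steady solitons with positive curvature operator were found by Lai \cite{Lai}, by Chan, Lai and Lee \cite{CLL}, and by Lavoyer and Peachey \cite{LP}. As far as we know, however, no such soliton other than Bryant's has been shown to arise from a closed flow. We will show that flying wings do arise in every dimension $n\ge6$.

We use the following notation. A steady gradient Ricci soliton $(M^n,g,f)$ is complete and satisfies
\begin{equation}
\Ric=\nabla^2f.
\end{equation}
It generates a Ricci flow by pulling back $g$ along the flow of $-\nabla f$. The scalar curvature is denoted by $R$.

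\begin{defi}
Let $(M,g(t))$, $t\in[0,T)$, $T<\infty$, be a Ricci flow on a closed oriented manifold. A \textbf{singularity model} is a complete nonflat smooth pointed limit of $(M,K_jg(t_j+K_j^{-1}t),p_j)$, $t\le0$, where $t_j\to T$ and $K_j\to\infty$.
\end{defi}

\begin{defi}
A \textbf{flying wing of angle} $\theta\in(0,\pi)$ is a steady gradient Ricci soliton with positive curvature operator whose asymptotic cone is a flat sector of angle $\theta$. A critical point of its potential is called its \textbf{tip}.
\end{defi}

Our main result is the following.

\begin{theo}\label{theo-main}
Let $n\ge6$ and $k\ge3$ be integers and let $\theta\in(0,\frac\pi2)$. There exist a flying wing $(\RR^n,\hat g,\hat f)$ of angle $\theta$ and a Ricci flow $(M^n,g(t))$, $t\in[0,T)$, on a closed oriented manifold such that:

(1) $\displaystyle\lim_{t\to T}\,(T-t)^{2-\frac2k}\max_MR(\cdot,t)=k^{-2}\big(\sin\tfrac\theta2\big)^{-\frac2k}$;

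(2) if $t_j\to T$ and $K_j=R(p_j,t_j)=\max_MR(\cdot,t_j)$, then the flows $(M,K_jg(t_j+K_j^{-1}t),p_j)$ converge smoothly to the Ricci flow generated by a multiple of $\hat g$, based at its tip.
\end{theo}

Thus the wing is the limit produced by Hamilton's own blow-up procedure. The wings in Theorem \ref{theo-main} are described by the next result.

\begin{theo}\label{theo-wing}
Let $m_1,m_2\ge2$, $n=m_1+m_2+2$ and $\theta\in(0,\frac\pi2)$. There exists an $O(m_1+1)\times O(m_2+1)$-invariant flying wing of angle $\theta$ on $\RR^n$, with scalar curvature $\sin^{-2}\frac\theta2$ at its tip. Along its $i$-th edge, it converges without rescaling to the product of a Euclidean space and the $(m_i+1)$-dimensional Bryant soliton with $\max R=1$.
\end{theo}

The solitons of \cite{LP} have the same symmetry group. They are obtained as limits of expanders, and we do not know whether some of them agree with ours. We give a separate construction because Theorem \ref{theo-main} requires precise asymptotics (see Theorem \ref{theo-asymptotics}).

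Chow, Deng and Ma \cite{CDM} studied steady singularity models according to whether or not their scalar curvature decays. They proved that a $\kappa$-noncollapsed steady gradient Ricci soliton with bounded curvature, with nonnegative Ricci curvature outside a compact set, and without uniform decay has a limit at infinity which is the product of a line and a steady soliton. Riemannian products give examples of this alternative. The following corollary shows that it also occurs for irreducible singularity models.

\begin{cor}\label{cor-main}
In every dimension $n\ge6$, there is a continuum of pairwise non-homothetic steady gradient Ricci soliton singularity models which have positive curvature operator and do not have uniform scalar curvature decay.
\end{cor}

The corollary fails in dimension $3$ by \cite{Br}. It also fails in dimension $4$. Indeed, by the recent works of Fang \cite{Fa} and Deng \cite{De}, a $\kappa$-noncollapsed steady $4$-soliton with positive curvature operator is the Bryant soliton or one of Lai's solitons, and its curvature decays. Our method does not cover dimension $5$. Nor does it decide whether Lai's $4$-dimensional solitons, whose asymptotic cones are rays, are singularity models. We expect that they are not.

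\begin{conj}
A $4$-dimensional steady gradient Ricci soliton singularity model with positive curvature operator is the Bryant soliton.
\end{conj}

Now, we describe the proof of Theorem \ref{theo-main}. Away from its edges, the wing is an $\Sp^{m_1}\times\Sp^{m_2}$-bundle over a translating sector in $\RR^2$. The normalized squared radii of the spheres are close to the linear functions $\langle e_i,x\rangle-t$, and to leading order they satisfy $(\partial_t-\Delta)q=-1$. The key idea is to substitute $x=\zeta^k$, where $\zeta\in\mathbb C$. This map is harmonic, so it preserves the equation. It is conformal, so it preserves the angle. The sector becomes a star-shaped region whose $k$ corners accelerate toward the origin and collide there at $t=0$. We place a rescaled wing at each corner and obtain an approximate Ricci flow. To correct it, we invert the linearized equation. Near the origin we use spectral theory on $\Sp^{m_1}\times\Sp^{m_2}\times\RR^2$, and everywhere else we use a single barrier. The barrier exists because the wing is positively curved.

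The blow-up rates, and the matching of a caloric polynomial with Bryant solitons, come from \cite{AIK}, where the base is an interval. Barriers for the Lichnerowicz equation go back to Anderson and Chow \cite{AC}, and they were developed in \cite{Br,Der,BK}. Closed flows with other prescribed singularities were constructed by Stolarski \cite{St1,St2}, who also removes finitely many unstable modes by the choice of initial data. Multiply warped flows over surfaces were studied in \cite{IKMS}.

The sections are arranged as follows. In Section \ref{sec-model}, we write down an explicit approximate wing with nonnegative curvature operator. Theorem \ref{theo-wing} is proved in Section \ref{sec-wing}. Section \ref{sec-liouville} contains the barrier and a Liouville theorem. The approximate singular flow is built in Section \ref{sec-approx}, and its linearized equation is solved in Section \ref{sec-linear}. Theorem \ref{theo-main} and Corollary \ref{cor-main} are proved in Section \ref{sec-final}. The appendix contains the asymptotics of the Bryant soliton and the statements (A1)--(A6) of the known results that we use.

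\section{Approximate flying wings}\label{sec-model}

From now on, $m_1,m_2\ge2$ and $\theta\in(0,\frac\pi2)$ are fixed, $n=m_1+m_2+2$, and $\G=O(m_1+1)\times O(m_2+1)$. We fix unit vectors $e_1,e_2\in\RR^2=\mathbb C$ with $\langle e_1,e_2\rangle=-\cos\theta$, and we write $E^{ij}=\langle e_i,e_j\rangle$. The sector $\{x:\langle e_i,x\rangle\ge0,\ i=1,2\}$ has angle $\theta$. The vector $w$ defined by $\langle e_i,w\rangle=1$ has length $1/\sin\frac\theta2$. We also fix a smooth cutoff function $\chi:\RR\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. We write $A\approx B$ if $A/B$ lies between two positive constants.

A \textbf{space-time} is a manifold with a time function $t$, a metric $g$ on the time slices, and a vector field $\tv$ with $\tv(t)=1$. We set
\[
\Box=\tv-\Delta,\qquad \E=\mathcal L_{\tv}g+2\Ric .
\]
It is a Ricci flow if $\E=0$. A symmetric $2$-tensor on the total space which is positive definite on the slices determines a space-time: $g$ is its restriction, and $\tv$ is orthogonal to the slices.

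Consider a doubly warped space-time over an open set of points $(x,t)\in\RR^2\times\RR$. We write it as
\begin{equation}\label{warped}
\begin{gathered}
g=\gamma+\sum_i2(m_i-1)q_i\,g_{\Sp^{m_i}},\\
\tv=\partial_t+V,\qquad \gamma(V,\cdot)=\omega+\sum_i\frac{m_i}2\,d\log q_i .
\end{gathered}
\end{equation}
For a function $u(x,t)$, we have
\begin{equation}\label{box}
\Box u=\partial_tu-\Delta_\gamma u+\langle\omega,du\rangle .
\end{equation}
The Ricci curvature formulas for warped products give $\E=\E_0+\sum_i\E_i\,g|_{\Sp^{m_i}}$, where
\begin{align}
q_i\E_i&=\Box q_i+\frac{|\nabla q_i|^2}{q_i}+1,\label{error-sphere}\\
\E_0&=\partial_t\gamma-\sum_i\frac{m_i}2(d\log q_i)^2+\mathcal L_{\omega^\sharp}\gamma+2K_\gamma\gamma,\label{error-base}
\end{align}
and $K_\gamma$ is the Gauss curvature. Each of our space-times comes with a length scale $\ell$. In the coordinates $(x,t)$, the notation $T=O(v)$ means that
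\[
\ell^{j+2l}|\partial_x^j\partial_t^lT|\le C_{j,l}\,v\quad\text{for all }j,l\ge0 .
\]

Let $(N_i,g_i,f_i)$ be the Bryant soliton of dimension $m_i+1$, normalized by $R_i+|\nabla f_i|^2=1$ and $\min f_i=0$. We identify $N_i$ with $\RR^{m_i+1}$ so that $f_i=|X_i|^2$. Since $|\nabla f_i|<1$,
\[
\sigma_i=g_i-df_i^2=b_i(f_i)\,df_i^2+2(m_i-1)Q_i(f_i)\,g_{\Sp^{m_i}},\qquad b_i=\frac{R_i}{1-R_i},
\]
is a smooth metric on $N_i$. By Lemma \ref{lem-bryant}, as $f\to\infty$,
\begin{equation}\label{bryant}
R_i,\,b_i=\frac{m_i}{2f}+O(f^{-7/4}),\qquad Q_i=f+\log f+c_i+O(f^{-3/4}),
\end{equation}
and these expansions may be differentiated any number of times in $f$.

On $\mathcal W=N_1\times N_2\times\RR$, we define $x\in\RR^2$ by $\langle e_i,x\rangle=f_i+t$, and we set
\[
s=1+\min\{f_1,f_2\},\qquad \ell=\sqrt s .
\]
The \textbf{approximate wing} is the space-time $(\bar g,\bar\tv)$ determined by
\begin{equation}\label{model}
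|dx|^2+\sigma_1+\sigma_2 .
\end{equation}
The metric $\bar g$ on $N_1\times N_2$ does not depend on $t$. It is complete since $\bar g\approx g_1+g_2$. Where $s\ge2$, it has the form \eqref{warped} with
\begin{equation}\label{model-warped}
\bar\gamma=|dx|^2+\sum_ib_i\,df_i^2,\quad q_i=Q_i(f_i),\quad
\bar\omega=\sum_i\Big(b_i-\frac{m_iQ_i'}{2Q_i}\Big)df_i=O(s^{-7/4}).
\end{equation}
The matrix $\bar G^{ij}=\bar g(\nabla f_i,\nabla f_j)$ is the inverse of $E^{-1}+\operatorname{diag}(b_1,b_2)$. Hence
\begin{equation}\label{Gbar}
\bar G^{ij}(f_1,f_2)=E^{ij}-\sum_l\frac{m_l}{2f_l}E^{il}E^{jl}+O(s^{-7/4}),
\end{equation}
and each derivative of the remainder in $f_1$ or $f_2$ gains a factor $s^{-1}$.

Suppose that $f_1$ stays bounded and $f_2\to\infty$. Let $y$ be the component of $x$ orthogonal to $e_1$. Then \eqref{model} converges to $g_1+2\,df_1\,dt+dt^2+dy^2+g_{\RR^{m_2}}$. This tensor determines the Ricci flow generated by $N_1\times\RR^{m_2+1}$. For a suitable sign of $y$, we have
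\begin{equation}\label{edge}
f_2+t=-(f_1+t)\cos\theta+y\sin\theta+\mathrm{const}.
\end{equation}
The other edge is similar. Together with \eqref{model-warped}, this shows that $\bar g$ has bounded geometry of all orders at the scale $\ell$.

\begin{lem}\label{lem-positive}
The metric $\bar g$ has nonnegative curvature operator.
\end{lem}

\begin{proof}
It is the metric induced on $\{v_1=v_2=0\}$ in $\RR^2\times(N_1,\sigma_1)\times(N_2,\sigma_2)$, where $v_i=f_i-\langle e_i,x\rangle$. In this product, let $A_i=\nabla^2v_i$ and $\Gamma_{ij}=\langle\nabla v_i,\nabla v_j\rangle$. The hypersurface $\{v_i=0\}$ of $\RR^2\times(N_i,\sigma_i)$ is isometric to $(N_i,g_i)\times\RR$, and $f_i$ agrees on it with the linear function $\langle e_i,x\rangle$. Therefore
\[
\Gamma_{ii}^{-1}A_i=\nabla^2_{g_i}f_i=\Ric_{g_i}\ge0,\qquad \Rm_{g_i}=\Rm_{\sigma_i}+\Gamma_{ii}^{-1}A_i\wedge A_i .
\]
Let $(\Gamma^{ij})$ be the inverse of $(\Gamma_{ij})$. By the Gauss equation,
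\[
\Rm_{\bar g}=\sum_i\Big(\Rm_{g_i}+(\Gamma^{ii}-\Gamma_{ii}^{-1})A_i\wedge A_i\Big)+2\Gamma^{12}A_1\wedge A_2 .
\]
We have $\Gamma^{ii}\ge\Gamma_{ii}^{-1}$, and $\Gamma^{12}>0$ because $\Gamma_{12}=-\cos\theta<0$. The Kulkarni--Nomizu product of two nonnegative forms is a nonnegative curvature operator. So every term is nonnegative.
\end{proof}

\section{Flying wings with prescribed asymptotics}\label{sec-wing}

In this section, we prove the following precise form of Theorem \ref{theo-wing}.

\begin{theo}\label{theo-asymptotics}
There is a $\G$-invariant steady gradient Ricci soliton $(\hat g,\hat f)$ on $N_1\times N_2$ with positive curvature operator, whose orbits have the same radii as those of $\bar g$, such that the following holds. Let $\hat\tv=(-\nabla\hat f,1)$ on $\mathcal W$, and set $\alpha=\hat g-\bar g$ and $\beta=\bar g(\hat\tv-\bar\tv,\cdot)$. Then:

(1) $\alpha=O(s^{-6/5})$ and $\ell\beta=O(s^{-6/5})$ where $s$ is large;

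(2) $\alpha$ and $\beta$ tend to zero with all derivatives as $f_1+f_2\to\infty$.
\end{theo}

Let $g(t)$, $t\in[0,T)$, be the maximal Ricci flow with $g(0)=\bar g$ whose curvature is bounded on compact time intervals \cite{Shi}. It is $\G$-invariant by uniqueness \cite{CZ}, and it has nonnegative curvature operator. Let $r_i$ be the radius of the $O(m_i+1)$-orbits. The sign of the sectional curvatures gives
\begin{equation}\label{radii}
|\nabla r_i|\le1,\qquad \langle\nabla r_1,\nabla r_2\rangle\le0,\qquad \partial_tr_i^2\le-2(m_i-1)(1-|\nabla r_i|^2).
\end{equation}
It also shows that $r_i$ is \emph{concave} along minimal geodesics between orbits.

We define smooth functions $\varphi_i$ by $r_i^2=2(m_i-1)Q_i(\varphi_i)$, so that $\varphi_i=f_i$ at $t=0$. On the flow $g(t)$, we set
\[
s=1+\min\{\varphi_1,\varphi_2\},\qquad G^{ij}=\langle\nabla\varphi_i,\nabla\varphi_j\rangle,\qquad D=G-\bar G(\varphi_1,\varphi_2).
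\]
By concavity, the sets $\{s\ge c\}$ are connected at each time. Applying \eqref{error-sphere} to both $g(t)$ and $N_i$, we obtain
\begin{equation}\label{phi}
\Box\varphi_i=-1+H_i(\varphi_i)\big(1-R_i(\varphi_i)-|\nabla\varphi_i|^2\big),\qquad H_i=\frac{Q_i'}{Q_i}-\frac{Q_i''}{Q_i'}=O(f^{-1}).
\end{equation}

We first compare $|\nabla r_i|^2$ with the Bryant profile, in the spirit of \cite{ACK,AIK}.

\begin{lem}\label{lem-gradient}
We have $|\nabla\varphi_i|^2\le1-R_i(\varphi_i)$ for all $t\in[0,T)$.
\end{lem}

\begin{proof}
We drop the index $i$ and set $z=|\nabla r|^2$. We have $\Box r=-(m-1+z)/r$ and $|\nabla^2r|^2\ge|\nabla z|^2/(4z)+mz^2/r^2$. By the Bochner formula,
\[
\Box z\le-\frac{|\nabla z|^2}{2z}-\frac2r\langle\nabla r,\nabla z\rangle+\frac{2(m-1)z(1-z)}{r^2}.
\]
Equality holds on the Bryant soliton, where $z=B(r)$ for some function $B$. The lemma asserts that $Z=z-B(r)\le0$. This is true at $t=0$, since $\bar g\ge\sigma_i+df_i^2=g_i$. Where $Z>0$, subtracting the equation for $B$ gives
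\[
\Box Z\le-\Big(\frac2r+\frac{B'}z\Big)\langle\nabla r,\nabla Z\rangle+\Big(B''-\frac{B'}r+\frac{2(m-1)(1-z-B)}{r^2}\Big)Z .
\]
The functions $B'/\sqrt B$, $B'/r$ and $B''$ are bounded, and $B(0)=1$. Hence
\[
\tfrac12\Box Z_+^2\le\Big(\big(r^{-1}+C\big)^2+C+\frac{2(m-1)(1-2B)}{r^2}\Big)Z_+^2\le CZ_+^2 .
\]
Moreover, $Z_+\le1-B(r)$ is bounded and vanishes where $r=0$. The maximum principle gives $Z_+=0$.
\end{proof}

\begin{lem}\label{lem-exterior}
There are constants $S$, $C$ and $C_j$ such that the following holds for all $t\in[0,T)$. The map $\varphi=(\varphi_1,\varphi_2)$ is a $C$-bi-Lipschitz diffeomorphism from $\{s\ge S\}/\G$ onto $[S-1,\infty)^2$, and on $\{s\ge S\}$ we have
\[
|D|\le Cs^{-5/4},\qquad|\nabla^jd\varphi_i|\le C_js^{-j/2}.
\]
\end{lem}

\begin{proof}
We fix $\varepsilon>0$ small, and then choose $S$ large. Note that $D=0$ at $t=0$. Assume that
\begin{equation}\label{bootstrap}
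|D|\le\varepsilon\quad\text{on }\{s\ge S\}\text{ for }0\le t\le t_* .
\end{equation}
Then $G$ is uniformly positive definite there. So $\varphi$ is a covering of the quadrant by the connected set $\{s\ge S\}/\G$, and hence a bi-Lipschitz diffeomorphism. In the three steps below, the constants do not depend on $S$ or $t_*$.

\textbf{Step 1:} Let $t\le t_*$ and $s_0=s(p,t)\ge S$. By the description above, $B(p,\sqrt{s_0};g(t))$ has volume at least $cs_0^{n/2}$. We claim that $|\Rm|\le C/s_0$ on
\[
B(p,c\sqrt{s_0};g(t))\times[\max\{0,t-cs_0\},t].
\]
If $t/s_0$ is small, this follows from (A2), since $s(p,0)\ge s_0$ by \eqref{radii}. Otherwise, it follows from (A1). On this set, $\varphi_i\ge s_0/2$ and $|d\varphi_i|\le1$ by \eqref{radii} and Lemma \ref{lem-gradient}. Differentiating \eqref{phi} gives a semilinear heat equation for $d\varphi_i$. Shi's estimates and interior parabolic estimates now give $|\nabla^jd\varphi_i|\le C_js_0^{-j/2}$ on a smaller set of the same form.

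\textbf{Step 2:} We have
\[
\Box G^{ij}=-2\langle\nabla^2\varphi_i,\nabla^2\varphi_j\rangle+\langle\nabla\Box\varphi_i,\nabla\varphi_j\rangle+\langle\nabla\varphi_i,\nabla\Box\varphi_j\rangle .
\]
By \eqref{Gbar} and \eqref{phi}, the last two terms are bounded by $C(s^{-1}|\nabla D|+s^{-2}|D|+s^{-3})$. In the coordinates $\varphi$, the base metric is $G^{-1}$. So the base part of $\nabla^2\varphi_i$ is bounded by $C|\nabla G|\le C(|\nabla D|+s^{-2})$. On $\Sp^{m_l}$, we have $\nabla^2\varphi_i=\frac{Q_l'}{2Q_l}G^{il}g$. Up to an error $C(s^{-2}|D|+s^{-11/4})$, the spheres therefore contribute
\[
-\sum_l\frac{m_l}{2\varphi_l^2}E^{il}E^{jl}.
\]
By \eqref{Gbar} and \eqref{phi}, this is also $\Box\bar G^{ij}(\varphi)$, up to an error $Cs^{-11/4}$. Hence
\[
|\Box D|\le C\big(|\nabla D|^2+s^{-1}|\nabla D|+s^{-2}|D|+s^{-11/4}\big).
\]
Since $|D|\le\varepsilon$, it follows that
\begin{equation}\label{D-ineq}
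\Box|D|^2\le C_0\big(s^{-2}|D|^2+s^{-7/2}\big)\quad\text{on }\{s\ge S\}.
\end{equation}
For $S$ large, we have $\Box\varphi_i^{-5/2}\ge2\varphi_i^{-7/2}$ and $\Box e^{-\varphi_i/2}\ge\frac18e^{-\varphi_i/2}$. So the right-hand side of
\begin{equation}\label{D-bound}
|D|^2\le\sum_i\Big(C_0\varphi_i^{-5/2}+\varepsilon^2e^{(S-1-\varphi_i)/2}\Big)
\end{equation}
is a supersolution of \eqref{D-ineq}. The inequality \eqref{D-bound} holds where $t=0$ or $s=S$. By the maximum principle, it holds on $\{s\ge S\}$ for $t\le t_*$.

\textbf{Step 3:} By \eqref{D-bound}, $|D|\le\varepsilon/4$ on $\{s\ge S+10\}$ if $S$ is large. By Step 1, $|\nabla D|\le CS^{-1/2}$ within distance $S^{1/4}$ of this set, so $|D|\le\varepsilon/2$ there. Let $p$ be a point of $\{s\ge S-1\}$ within distance $\frac12S^{1/4}$ of $\{s\ge S+10\}$. Lifting a diagonal segment through $\varphi$, we see that this distance is in fact at most $C$. Since $\{s\ge S-1\}$ is connected, all of its points have this property. Thus $|D|\le\varepsilon/2$ on $\{s\ge S-1\}$ for $t\le t_*$.

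On a compact time interval, $\partial_t\varphi_i$ and $\partial_tD$ are bounded on $\{s\ge2\}$, by interior estimates at a fixed scale. So \eqref{bootstrap} extends beyond $t_*$. Hence it holds on $[0,T)$, and the lemma follows from Step 1 and \eqref{D-bound}.
\end{proof}

\begin{lem}\label{lem-immortal}
We have $T=\infty$. Uniformly in $t$, the curvature is bounded, the volumes of unit balls are bounded below, and every point lies within bounded distance of $\{s\ge2S\}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem-exterior}, a point with $s\ge S$ lies within distance $CS$ of $\{s\ge2S\}$. Suppose that $s(p)<S$, and take a minimal geodesic from $\{s\ge2S\}$ to $p$. It meets $\{s=S\}$ within length $CS$. At that point, some $r_i$ has lost at least a quarter of its initial value. Since $r_i$ is concave and nonnegative, the geodesic has length at most $4CS$. The volume bound now follows from the Bishop--Gromov theorem. The curvature bound follows from (A1), and it implies that $T=\infty$.
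\end{proof}

We can now construct the soliton.

\begin{proof}[Proof of Theorem \ref{theo-asymptotics}]
\textbf{Step 1:} Let $o$ be the origin. By Hamilton's compactness theorem, the flows based at $(o,t_j)$, $t_j\to\infty$, subconverge to an eternal Ricci flow with a $\G$-action. The limit inherits \eqref{radii} and Lemmas \ref{lem-gradient}--\ref{lem-immortal}. In particular, each set $\{\varphi_1,\varphi_2\le c\}$ stays within bounded distance of $o$. At every fixed point of the manifold, $r_i\to0$ as $t\to\infty$, since $\partial_tr_i^2\le-2(m_i-1)(1-B_i(r_i))$. Also, $\partial_tR\ge0$ by (A3). So the supremum of $R$ is approached within bounded distance of $o$. Taking a second limit, we obtain an eternal flow on a manifold $\hat M$, with the same properties, on which $R$ attains its maximum.

\textbf{Step 2:} We show that the curvature operator is positive. At a time given by (A4), its image is a parallel Lie algebra. At $o$, this is a $\G$-submodule of
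\[
\mathfrak{so}(m_1+1)\oplus\mathfrak{so}(m_2+1)\oplus(\RR^{m_1+1}\otimes\RR^{m_2+1}).
\]
If it contains the last summand, it is $\mathfrak{so}(n)$. Otherwise, it lies in the sum of the first two. By the Ambrose--Singer and de Rham theorems, the universal cover is then a product, and $SO(m_i+1)$ acts only on the $i$-th factor. This gives $G^{12}\equiv0$, whereas $G^{12}\to-\cos\theta$ as $s\to\infty$. So $\Rm>0$ at arbitrarily negative times, and hence at all times.

By the Gromoll--Meyer theorem, $\hat M$ is simply connected. By (A5), the flow is generated by a steady gradient Ricci soliton $(\hat g,\hat f)$. Averaging, we may assume that $\hat f$ is $\G$-invariant. It is strictly convex and has its minimum at $o$, so it is proper.

\textbf{Step 3:} We choose coordinates. The gradient flow of $\hat f$ identifies $\hat M$ equivariantly with $\RR^{m_1+1}\times\RR^{m_2+1}$. There, $\varphi_i=a_i|X_i|^2$ for smooth positive functions $a_i$. Consider the proper equivariant map
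\[
\Phi=(\sqrt{a_1}X_1,\sqrt{a_2}X_2):\hat M\to N_1\times N_2 .
\]
It is a local diffeomorphism at $p$ if the gradients of those $r_i$ which are nonzero at $p$ are linearly independent. Take a minimal geodesic from $p$ to an orbit on which both radii are larger. By concavity, both radii have positive derivative along it at $p$. So their gradients are nonzero and not opposite. They do not point in the same direction either, since $\langle\nabla r_1,\nabla r_2\rangle\le0$. Hence $\Phi$ is a diffeomorphism. We use it to identify $\hat M$ with $N_1\times N_2$, so that $\varphi_i=f_i$.

By Lemma \ref{lem-exterior} and \eqref{phi}, $D=O(1)$ and $|D|\le Cs^{-5/4}$ where $s\ge2S$. Interpolation gives $D=O(s^{-6/5})$. Thus $\alpha=(G^{-1}-\bar G^{-1})_{ij}\,df_i\,df_j=O(s^{-6/5})$. Since $f_i=\langle e_i,x\rangle-t$, equations \eqref{box} and \eqref{phi} give
\[
\langle\hat\omega,df_i\rangle=\Box f_i+1+\Delta_{\hat\gamma}f_i=O(s^{-17/10}).
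\]
Comparing with \eqref{model-warped}, we get $\beta=O(s^{-17/10})$. This proves (1).

\textbf{Step 4:} By (1), it suffices to prove (2) near points $p_j$ with $f_1(p_j)=0$ and $f_2(p_j)\to\infty$; the other edge is similar. A subsequence of the flows based at $p_j$ converges to a steady gradient Ricci soliton. The spheres $\Sp^{m_2}$ converge to a flat factor $\RR^{m_2}$. The other factor is a limit at infinity of the fixed point set of $O(m_2)$, which is complete and totally geodesic. By (A6), it splits off a line. It is nonflat by Lemma \ref{lem-gradient}, so $O(m_1+1)$ fixes the direction of this line. Thus it equals $N'\times\RR$, where $N'$ is a rotationally symmetric steady soliton, that is, a multiple of $N_1$. Since $G^{11}\to1$ as $s\to\infty$, we have $N'=N_1$, and $\varphi_1$ converges to the potential $f_1$ of $N_1$.

By Lemma \ref{lem-gradient} and \eqref{phi}, $f_2-f_2(p_j)$ subconverges smoothly to a function $u$ with $|\nabla u|\le1$ and $\Box u=-1$. Let $y$ be the coordinate on the line, and set
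\[
v=u+t+(f_1+t)\cos\theta-y\sin\theta .
\]
Then $\Box v=0$. Since $G\to E$ as $s\to\infty$, we can choose the sign of $y$ so that $|\nabla v|\to0$ uniformly as $f_1\to\infty$. Now $\Box|\nabla v|^2\le0$ and $\Box e^{-f_1/2-t/4}\ge0$. For every $\epsilon>0$ and $t\ge t_0$, the maximum principle gives
\[
|\nabla v|^2\le\epsilon+C_\epsilon e^{-f_1/2-(t-t_0)/4}.
\]
Letting $t_0\to-\infty$ and $\epsilon\to0$, we see that $v$ is constant. So \eqref{edge} holds in the limit. Hence $(\hat g,\hat\tv)$ and $(\bar g,\bar\tv)$ have the same limit in our coordinates, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-wing}]
The limits along the edges were found above. On a time slice, the map $x$ is $1$-Lipschitz for $\bar g$, and its fibers have diameter at most $C(1+|x|)^{1/2}$. The base metric $\bar\gamma$ tends to $|dx|^2$ as $s\to\infty$, and every point lies within bounded distance of any given set $\{s\ge c\}$. By Theorem \ref{theo-asymptotics}(2), the asymptotic cone of $\hat g$ is therefore the sector of angle $\theta$. As $s\to\infty$, we have $R\to0$ and $\langle\nabla\hat f,\nabla f_i\rangle=-\hat\tv(f_i)\to1$. Since $R+|\nabla\hat f|^2$ is constant,
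\begin{equation}\label{tip}
R+|\nabla\hat f|^2=|w|^2 .
\end{equation}
So $R\le|w|^2=\sin^{-2}\frac\theta2$, with equality exactly at the tip.
\end{proof}

\section{A Liouville theorem}\label{sec-liouville}

We recall the Ricci--DeTurck equation relative to a space-time $(g,\tv)$. Let $h$ be a small symmetric $2$-tensor, and let $Z$ be the $(g+h)$-trace of $\nabla^{g+h}-\nabla^g$. Then $(g+h,\tv-Z)$ is a Ricci flow if and only if
\begin{equation}\label{deturck}
\PP h=-\E+\NN(h),\qquad \PP=\mathcal L_\tv-\Delta_L .
\end{equation}
Here $\Delta_L$ is the Lichnerowicz Laplacian, and $\NN(h)=h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h$, with coefficients that depend smoothly on $h$. Let $\V$ be the largest eigenvalue of the term $h\mapsto2\Rm(h)$ in $\Delta_L$. Where $h\ne0$, we have
\begin{equation}\label{kato}
\Box|h|\le(\V+|\E|)|h|+\frac{\langle\PP h,h\rangle}{|h|} .
\end{equation}
If the sectional curvatures $K_{ij}$ are nonnegative and $h$ has eigenvalues $h_i$, then $\langle\Rm(h),h\rangle=\sum K_{ij}h_ih_j\le\sum\Ric_{ii}h_i^2$. In this case,
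\begin{equation}\label{potential}
\V\le2\Ric_{\max}.
\end{equation}

We fix $\nu\in(\frac{11}{10},\frac98)$; a countable set of values will be excluded in Section \ref{sec-linear}. Consider a space-time with functions $s\ge1$ and $\ell$. Let $\Omega(p)$ be the backward parabolic neighborhood of $p$ of size $c\,\ell(p)$, for a small fixed $c$. In all of our applications, the geometry of $\Omega(p)$ is bounded at the scale $\ell(p)$, and $s$ and $\ell$ vary on $\Omega(p)$ by bounded factors. Let $\|T\|_p$ be the sum of $\sup_{\Omega(p)}|T|$ and $\ell(p)^{1/2}$ times the parabolic $\frac12$-H\"older seminorm of $T$ on $\Omega(p)$. We define
\[
\|h\|_\X=\sup_p\,s^\nu\sum_{j=0}^2\ell^j\|\nabla^jh\|_p,\qquad\|F\|_\Y=\sup_p\,s^\nu\ell^2\|F\|_p .
\]
For $h$ and $h'$ small in $\X$, we have
\begin{equation}\label{quadratic}
\|\NN(h)-\NN(h')\|_\Y\le C\big(\|h\|_\X+\|h'\|_\X\big)\|h-h'\|_\X .
\end{equation}
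On $N_i\times\RR^{n-m_i-1}$, we take $s=1+f_i$ and $\ell=\sqrt s$.

\begin{theo}\label{theo-liouville}
There is a constant $\varepsilon_0>0$ with the following property. Consider the Ricci flow generated by $\hat g$ or by $N_i\times\RR^{n-m_i-1}$, for $t\le0$. If $\PP h=\NN(h)$ and $\|h\|_\X\le\varepsilon_0$, then $h=0$.
\end{theo}

We first construct the barriers.

\begin{lem}\label{lem-barrier}
There are positive constants $A$, $A'$ and $c$ such that the functions
\[
\psi_i=(1+f_i)^{-\nu}+Ae^{-f_i},\qquad\Psi=(\psi_1^{20}+\psi_2^{20})^{1/20}+A'e^{-\hat f}
\]
have the following properties:

(1) $\Box\psi_i\ge(\V+c/s)\psi_i$ on $N_i\times\RR^{n-m_i-1}$;

(2) $\Psi\approx s^{-\nu}$, and for large $s$, as a function of $(f_1,f_2)$,
\[
f_1^jf_2^l|\partial_1^j\partial_2^l\Psi|\le C_{j,l}\Psi,\qquad-s(\partial_1+\partial_2)\Psi\ge(1+c)\Psi;
\]

(3) $\Box\Psi\ge(\V+c/s)\Psi$ on the wing.
\end{lem}

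\begin{proof}
On a steady gradient Ricci soliton, $\Box e^{-f}=Re^{-f}$. If the sectional curvature is positive and the dimension is at least $3$, then $R>2\Ric_{\max}$. By \eqref{potential}, $e^{-f_i}$ and $e^{-\hat f}$ are strict supersolutions of $\Box-\V$.

As $f_i\to\infty$, we have $2\Ric_{\max}=(1+o(1))/f_i$ on $N_i$, and $\Box(1+f_i)^{-\nu}=(\nu+o(1))f_i^{-\nu-1}$. Since $\nu>1$, (1) holds when $A$ is large.

Let $\Psi_0$ be the first term of $\Psi$. The second term and its derivatives decay exponentially in $f_1+f_2$, so it suffices to prove (2) for $\Psi_0$. Only the last inequality needs an argument. With $y=\min f_i/\max f_i\in(0,1]$, we have, as $s\to\infty$,
\[
-\frac{s(\partial_1+\partial_2)\Psi_0}{\Psi_0}=\nu\,\frac{1+y^{20\nu+1}}{1+y^{20\nu}}+o(1)\ge\nu-\frac1{20}+o(1),
\]
and $\nu-\frac1{20}>1$.

On the wing, as $s\to\infty$, we have $s\V\le1+o(1)$ and $s\Box\Psi_0=-s(\partial_1+\partial_2)\Psi_0+o(\Psi_0)$. Along the $i$-th edge, $\Psi_0$ converges smoothly to $\psi_i$. So $\Psi_0$ satisfies (3) outside a compact set. Then $\Psi$ satisfies (3) everywhere if $A'$ is large and $c$ is small.
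\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-liouville}]
We treat the wing; in the other case, one replaces $\Psi$ by $\psi_i$. By \eqref{kato} and Lemma \ref{lem-barrier}, the bounded function $u=|h|/\Psi$ satisfies
\[
\ell^2\Box u\le C\ell|\nabla u|-cu+C\|\PP h\|_\Y
\]
where it is positive. Suppose that $h\ne0$. For small $\delta>0$, choose $p$ with $u(p)>\sup u-\delta/2$. Let $\phi$ be a cutoff function at the scale $\ell(p)$ which equals $1$ at $p$ and vanishes on the parabolic boundary of $\Omega(p)$. Then $u+\delta\phi$ attains its maximum over $\Omega(p)$ away from this boundary. At such a point, $cu\le C\delta+C\|\PP h\|_\Y$. Letting $\delta\to0$, we get $\sup u\le C\|\PP h\|_\Y$. By the Schauder estimates and \eqref{quadratic},
\[
\|h\|_\X\le C\|\NN(h)\|_\Y\le C\|h\|_\X^2 .
\]
This is impossible if $\varepsilon_0$ is small.
\end{proof}

\section{An approximate singular Ricci flow}\label{sec-approx}

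In this section, we pull the wing back by $\zeta\mapsto\zeta^k$, where $k\ge3$. Let $\tau=-t\ge0$. We choose a smooth positive function $\rho(\zeta,\tau)$ on $(\mathbb C\times[0,\infty))\setminus\{0\}$ such that $\rho(c\zeta,c^2\tau)=c\rho(\zeta,\tau)$ for $c>0$, and $\rho=|\zeta|$ where $|\zeta|^2\ge\tau$. We set
\begin{gather*}
\lambda=k\rho^{k-1},\qquad\eta=\lambda/\rho,\qquad P_i=\langle e_i,\zeta^k\rangle,\\
u_i=\tau+P_i+\lambda^2(\log\lambda^2-c_i),
\end{gather*}
where $c_i$ is the constant in \eqref{bryant}. The polynomials $P_i$ are harmonic, and $|\nabla P_i|=\lambda$ where $\rho=|\zeta|$. Note that $\eta\to0$ as $\rho\to0$. For small $\rho_0$, and then small $\tau_1$, let
\[
\mathcal U=\big\{(\zeta,X_1,X_2,t):|\zeta|\le\rho_0,\ 0\le\tau\le\tau_1,\ (\zeta,t)\ne0,\ |X_i|^2=u_i\big\},
\]
where $X_i\in\RR^{m_i+1}$. On $\mathcal U$, we define
\[
f_i=u_i/\lambda^2,\qquad s=1+\min\{f_1,f_2\},\qquad\ell=\lambda\sqrt s .
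\]

\begin{theo}\label{theo-approx}
There is a space-time $(\tilde g,\tilde\tv)$ on $M\times[-\tau_1,0)$, with $M$ closed, connected and oriented, which contains $\mathcal U\cap\{t<0\}$. The functions $\rho$, $s$ and $\ell$ extend to it, and the following statements hold.

(1) For each $c>0$, the set $\{\rho\ge c\}$ extends to a compact set of times $t\le0$ on which all data are smooth.

(2) If $\rho(p_j)\to0$, then a subsequence of the space-times based at $p_j$ and rescaled by $\ell(p_j)^{-2}$ converges smoothly to a Ricci flow. Up to scaling, the limit is:
\begin{itemize}
\item[(a)] the wing $\hat g$, if $f_1(p_j)$ and $f_2(p_j)$ are both bounded;
\item[(b)] $N_i\times\RR^{n-m_i-1}$, if only $f_i(p_j)$ is bounded;
\item[(c)] a product of shrinking round spheres and a Euclidean space, if $s(p_j)\to\infty$.
\end{itemize}
In cases (a) and (b), the bounded functions $f_i$ converge to the functions $f_i$ on the limit. In case (c), $2\ell^2\Ric_{\max}(p_j)\to1$.

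(3) $s^\nu\ell^2\|\E\|_p\to0$ as $\rho(p)\to0$.
\end{theo}

We divide $\mathcal U$ into an outer and an inner region,
\[
\mathcal O=\{\tau\le2\rho^2\eta^{1/2}\},\qquad\mathcal I=\{\tau\ge\rho^2\eta^{1/2}\}.
\]
We have $|u_i-\tau|\le C\rho^2\eta$. Therefore
\begin{align}
&\rho=|\zeta|,\qquad f_i\le C\eta^{-3/2}&&\text{on }\mathcal O,\label{outer}\\
&u_i=\tau(1+O(\eta^{1/2})),\qquad c\eta^{-3/2}\le s\le C\eta^{-2}&&\text{on }\mathcal I.\label{inner}
\end{align}
In particular, $u_i$ vanishes only in $\mathcal O$. There $du_i=dP_i+o(\lambda)$, so $du_1$ and $du_2$ are linearly independent. Hence $\mathcal U$ is a smooth manifold and $t$ is a submersion.

For a tensor $T$ on $N_1\times N_2=\RR^n$, let $T^\lambda$ be the tensor on $\mathcal U$ obtained by evaluating the Cartesian coefficients of $T$ at $(X_1,X_2)/\lambda$. The \textbf{outer solution} is the space-time on $\mathcal O$ determined by
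\[
|d\zeta|^2+\sigma_1^\lambda+\sigma_2^\lambda .
\]
It is smooth, also where $X_i=0$. Where $s\ge2$, it has the form \eqref{warped} in the coordinates $(\zeta,t)$. Since $\partial_tu_i=-1$ on $\mathcal O$, the data are
\begin{gather*}
q_i=\lambda^2Q_i(f_i),\qquad\gamma=|d\zeta|^2+\sum_i\lambda^{-2}b_i(f_i)\,du_i^2,\\
\omega=\sum_i\Big(\lambda^{-2}b_i(f_i)\,du_i-\frac{m_i}2\,d\log q_i\Big).
\end{gather*}

\begin{lem}\label{lem-outer}
Where $s\ge2$, the outer solution satisfies $\ell\omega=O(s^{-9/8})$ and $\ell^2\E=O(s^{-9/8})$.
\end{lem}

\begin{proof}
By \eqref{outer}, $\eta\le Cs^{-2/3}$ and $\eta|\log\lambda|\le Cs^{-5/8}$. The quantities below are built from $\lambda$, $u_i$ and $P_i$. So each derivative in $\zeta$ costs at most a factor
\[
C\Big(\frac1\rho+\frac\lambda{\ell^2}\Big)\le C\lambda^{-1}s^{-2/3}=C\ell^{-1}s^{-1/6}.
\]
In this proof, all $O$-terms obey this better rule. By \eqref{bryant},
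\begin{equation}\label{q-outer}
q_i=\tau+P_i+\lambda^2\log u_i+O(\lambda^2s^{-3/4}).
\end{equation}
It follows that
\begin{gather*}
du_i,\ dq_i=dP_i+O(\lambda s^{-5/8}),\qquad q_i=u_i\big(1+O(s^{-3/4})\big),\\
\lambda^{-2}b_i(f_i)=\frac{m_i}{2u_i}\big(1+O(s^{-3/4})\big),\qquad\gamma=|d\zeta|^2+O(s^{-1}).
\end{gather*}
Hence $\omega=O(\lambda\ell^{-2}s^{-5/8})=O(\ell^{-1}s^{-9/8})$ and $K_\gamma=O(\ell^{-2}s^{-4/3})$. Since $P_i$ is harmonic and $|\nabla P_i|=\lambda$, we have
\[
\Delta_\gamma q_i=O(s^{-2/3-5/8}),\qquad\frac{|\nabla q_i|^2}{q_i}=\frac1{f_i}+O(s^{-13/8}).
\]
Also, $\partial_tq_i=-Q_i'(f_i)=-1-f_i^{-1}+O(s^{-7/4})$. So \eqref{box} and \eqref{error-sphere} give $q_i\E_i=O(s^{-9/8})$, and we note that $q_i\ge c\ell^2$. Finally, both $\partial_t\gamma=-\sum_i\lambda^{-4}b_i'(f_i)\,du_i^2$ and $\sum_i\frac{m_i}2(d\log q_i)^2$ are equal to
\[
\sum_i\frac{m_i}{2u_i^2}\,dP_i^2+O(\ell^{-2}s^{-13/8}).
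\]
The estimate for $\E_0$ now follows from \eqref{error-base}.
\end{proof}

For a polynomial $A(\zeta,\bar\zeta)$, consider the finite sum
\[
\mathcal SA=\sum_{j\ge0}\frac{(-\tau)^j}{j!}\Big(\log\tau-\sum_{l=1}^j\frac1l\Big)\Delta^jA,
\]
where $\Delta$ is the flat Laplacian. It satisfies $(\partial_t-\Delta)\mathcal SA=-A/\tau$. Let
\[
U=\mathcal S\big(k^2|\zeta|^{2k-2}\big),\qquad U_0=\mathcal S\Big(\sum_im_i\det\nabla^2P_i\Big).
\]
The \textbf{inner solution} is the space-time \eqref{warped} on $\mathcal I$ with
\[
q_i=\tau+P_i+U,\qquad\gamma=(1+U_0)|d\zeta|^2+\sum_i\frac{m_i}{2\tau}\,dP_i^2,\qquad\omega=0 .
\]

\begin{lem}\label{lem-inner}
The inner solution satisfies $\ell^2\E=O(s^{-5/4})$. On $\mathcal I\cap\mathcal O$, the data $\gamma$, $\log q_i$ and $\ell\omega$ of the inner and outer solutions differ by $O(s^{-9/8})$.
\end{lem}

\begin{proof}
By \eqref{inner}, $\ell^2\approx\tau$, $\eta\le Cs^{-1/2}$ and $|\log\tau|\le C\log s$. We have
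\begin{equation}\label{U}
U=|\nabla P_i|^2\log\tau+O(\tau\eta^2\log s),\qquad U_0=O(\eta^2\log s),
\end{equation}
and $dU=O(\lambda\eta\log s)$. Therefore
\[
q_i=\tau\big(1+O(s^{-1/4})\big),\quad dq_i=dP_i+O(\lambda s^{-1/4}),\quad\gamma=|d\zeta|^2+O(s^{-1}\log s).
\]
Since $(\partial_t-\Delta)q_i=-1-|\nabla P_i|^2/\tau$, equation \eqref{error-sphere} gives $q_i\E_i=O(s^{-5/4})$. Linearizing the Gauss curvature at the flat metric, we get
\[
2K_\gamma=-\Delta U_0+\frac1\tau\sum_im_i\det\nabla^2P_i+O(\tau^{-1}s^{-3/2})=-\partial_tU_0+O(\tau^{-1}s^{-3/2}).
\]
On the other hand,
\[
\partial_t\gamma-\sum_i\frac{m_i}2(d\log q_i)^2=\partial_tU_0\,|d\zeta|^2+O(\tau^{-1}s^{-5/4}).
\]
So $\tau\E_0=O(s^{-5/4})$ by \eqref{error-base}.

On $\mathcal I\cap\mathcal O$, we have $s\approx\eta^{-3/2}$ and $|\nabla P_i|=\lambda$. Thus $\eta^2\log s\le Cs^{-5/4}$ and $u_i/\tau=1+O(s^{-1/3})$. By \eqref{q-outer}, the estimates following it, and \eqref{U}, the differences of $\log q_i$ and of $\gamma$ are $O(s^{-5/4})$. The difference of $\ell\omega$ is estimated in Lemma \ref{lem-outer}.
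\end{proof}

Now, we glue the pieces together.

\begin{proof}[Proof of Theorem \ref{theo-approx}]
On $\mathcal I\cap\mathcal O$, we interpolate the data $(\gamma,\log q_i,\omega)$ with the cutoff $\chi(\tau\rho^{-2}\eta^{-1/2})$. Next, we insert the exact wing. Let
\[
\chi_1=\chi\big(\eta^{1/2}(f_1+f_2)\big).
\]
Its support lies in $\mathcal O\setminus\mathcal I$. We add the metric dual of $\chi_1\lambda^{-1}\beta^\lambda$ to the time vector field, and then we add $\chi_1\alpha^\lambda$ to the metric. This defines $(\tilde g,\tilde\tv)$ on $\mathcal U$.

On the support of $\chi_1$, we have $\partial_tf_1=\partial_tf_2=-\lambda^{-2}$ and $|\partial_\zeta^jf_i|\le C_j\lambda^{-1}\rho^{1-j}$ for $j\ge1$. By Theorem \ref{theo-asymptotics}(1), the insertion therefore changes $\gamma$ and $\ell\omega$ by $O(s^{-6/5})$ for large $s$. By \eqref{box}--\eqref{error-base}, a change of $(\gamma,\log q_i,\ell\omega)$ by $O(s^{-9/8})$ changes $\ell^2\E$ by $O(s^{-9/8})$. Hence Lemmas \ref{lem-outer} and \ref{lem-inner} give
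\begin{equation}\label{total}
\ell^2\E=O(s^{-9/8})\quad\text{where $s$ is large.}
\end{equation}

We prove (2). If $s(p_j)\to\infty$, the estimates above show that near $p_j$,
\[
\gamma\to|d\zeta|^2,\quad\ell V\to0,\quad\ell\,d\log q_i\to0,\quad\partial_tq_i\to-1,\quad q_i/u_i\to1 .
\]
This gives (c). Suppose that $s(p_j)$ is bounded. Let $\zeta_j$, $t_j$ and $\lambda_j$ be the values at $p_j$, and use the coordinates
\[
x=\lambda_j^{-2}(\zeta^k-\zeta_j^k),\qquad t'=\lambda_j^{-2}(t-t_j),\qquad X'=X/\lambda_j .
\]
Since $\eta|\log\lambda|\to0$, we have, smoothly on bounded sets of $(x,t')$,
\[
\frac\lambda{\lambda_j}\to1,\qquad\lambda_j^{-2}|d\zeta|^2\to|dx|^2,\qquad\lambda_j^{-2}\big(u_i-u_i(p_j)\big)\to\langle e_i,x\rangle-t' .
\]
In case (a), the rescaled outer solution therefore converges to \eqref{model}, and $\chi_1=1$ near $p_j$. So the limit is $(\hat g,\hat\tv)$. In case (b), the outer solution converges to the edge limit found in Section \ref{sec-model}, and the inserted terms tend to zero by Theorem \ref{theo-asymptotics}(2). This proves (2). It also shows that $\tilde g$ is positive definite if $\rho_0$ and $\tau_1$ are small.

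All the limits are Ricci flows, so (3) holds along sequences on which $s$ is bounded. Along sequences with $s\to\infty$, it follows from \eqref{total}, since $\nu<\frac98$.

It remains to close up the manifold. Where $u_i=0$, we have
\[
|\zeta|\,\partial_{|\zeta|}u_i=-k\tau+(k-2+o(1))\lambda^2\log\lambda^2<0 .
\]
So for $t<0$, the slice of $\mathcal U$ lies over a star-shaped set, and it is connected. It is oriented, being a regular level set. For small $\tau_1$, the curves $\{u_i=0\}$ meet the circle $|\zeta|=\rho_0$ transversally and at distinct points. Thus the slices are compact manifolds with boundary, and near the boundary all data are smooth up to $t=0$. We modify $\tilde\tv$ near the boundary so that it is tangent to it. Its flow then identifies all slices with $t<0$. Let $M$ be the double of a slice. We extend $\tilde g$, $\rho$, $s$ and $\ell$ to the second half in any way that is smooth and positive for $t\in[-\tau_1,0]$, with $s\ge1$. Then (1) holds.
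\end{proof}

\section{The linearized equation}\label{sec-linear}

In this section, we work on the space-time of Theorem \ref{theo-approx}, restricted to $t\in[-\tau_0,0)$. The neighborhoods $\Omega(p)$ are cut off at $t=-\tau_0$. By parts (1) and (2) of that theorem, the Schauder estimates hold at the scale $\ell$ with uniform constants.

Let $\xi=\zeta/\sqrt\tau$. On the cylinder $\RR^2\times\Sp^{m_1}\times\Sp^{m_2}$, where the spheres have $\Ric=\frac12g$, consider the operator
\[
\mathcal A=\Delta-\tfrac12\nabla_\xi+2\Rm
\]
on symmetric $2$-tensors. It is self-adjoint on $L^2(e^{-|\xi|^2/4})$ and has discrete spectrum. We choose $\nu$ so that $-\kappa$ is not an eigenvalue, where $\kappa=(k-2)\nu$.

\begin{theo}\label{theo-inverse}
For all small $\tau_0$, there is a linear map $\mathcal R:\Y\to\X$ with $\PP\mathcal RF=F$, whose norm is bounded independently of $\tau_0$.
\end{theo}

No initial condition is imposed on $\mathcal RF$. We first show that the barrier of the wing works away from a parabolic neighborhood of the origin. Let $W=\Psi(f_1,f_2)$ on $\mathcal U$, and extend it in the same way as $s$. Then $W\approx s^{-\nu}$.

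\begin{lem}\label{lem-global}
There are positive constants $c$ and $\Lambda$ such that
\[
\Box W+(\Lambda+\Theta)W\ge\big(\V+|\E|+c\ell^{-2}\big)W
\]
for small $\tau$, where $\Theta=\Lambda\tau^{-1}\chi(|\xi|/\Lambda)$ on $\mathcal U$ and $\Theta=0$ elsewhere.
\end{lem}

\begin{proof}
Let $p_j$ be a sequence with $\rho\to0$ and $\tau/\rho^2\to0$. We claim that
\begin{equation}\label{liminf}
\liminf_{j\to\infty}\ \ell^2\Big(\frac{\Box W}W-\V-|\E|\Big)(p_j)>0 .
\end{equation}
We apply Theorem \ref{theo-approx}. In case (a), $W$ converges to $\Psi$, and in case (b) it converges to $\psi_i$. So \eqref{liminf} follows from Lemma \ref{lem-barrier}. In case (c), we have $\rho=|\zeta|$ near $p_j$, and hence $\partial_tf_i=-\lambda^{-2}$. Moreover, $\ell/\rho\to0$ and $\lambda/\ell\to0$. So $\ell\partial_\zeta\log f_i$ and $\ell^2\partial_\zeta^2\log f_i$ tend to zero. By \eqref{box},
\[
\ell^2\Box W=-s(\partial_1+\partial_2)\Psi+o(\Psi).
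\]
Since $\ell^2\V\le1+o(1)$ by \eqref{potential}, the claim follows from Lemma \ref{lem-barrier}(2).

By \eqref{liminf}, there is $\delta>0$ such that the inequality holds without the term $(\Lambda+\Theta)W$ wherever $\rho\le\delta$ and $\tau\le\delta\rho^2$. Everywhere, $|\Box W|/W$, $|\V|$ and $|\E|$ are at most $C\ell^{-2}$. Where $\rho\ge\delta$, the function $\ell^{-2}$ is bounded. Where $\tau\ge\delta\rho^2$ and $\tau$ is small, $|\xi|$ is bounded and $\ell^2\approx\tau$. So it suffices to take $\Lambda$ large.
\end{proof}

Let $\PP_0$ be the operator $\PP$ of the shrinking cylinder $|d\zeta|^2+\sum_i2(m_i-1)\tau g_{\Sp^{m_i}}$. In the next lemma, norms are taken on this cylinder, with $\ell=\sqrt\tau$.

\begin{lem}\label{lem-cylinder}
Suppose that $F$ is supported in $\{|\xi|\le2\Lambda\}$ and that $\tau\|F\|_p\le\tau^\kappa$ for $0<\tau\le\tau_0$. Then $\PP_0h=F$ has a solution, depending linearly on $F$, such that
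\[
\sum_{j=0}^2\tau^{j/2}\|\nabla^jh\|_p\le C\tau^\kappa(1+|\xi|)^{2\kappa+1+\nu}.
\]
The constant $C$ does not depend on $\tau_0$.
\end{lem}

\begin{proof}
Let $\vartheta=-\log\tau$ and $\vartheta_0=-\log\tau_0$. After rescaling, the equation becomes $\partial_\vartheta h=\mathcal Ah+\tau F$. Let $\Pi$ be the projection onto the eigenspaces of $\mathcal A$ with eigenvalue greater than $-\kappa$. We set
\[
h(\vartheta)=\int_{\vartheta_0}^\vartheta e^{(\vartheta-\vartheta')\mathcal A}(1-\Pi)(\tau F)\,d\vartheta'-\int_\vartheta^\infty e^{(\vartheta-\vartheta')\mathcal A}\Pi(\tau F)\,d\vartheta' .
\]
Since $-\kappa$ is not an eigenvalue, the weighted $L^2$ norm of $h(\vartheta)$ is at most $Ce^{-\kappa\vartheta}$.

The eigenspaces are spanned by products of Hermite polynomials in $\xi$ and tensors independent of $\xi$. If the polynomial has degree $j$, the eigenvalue is at most $1-j/2$, by \eqref{potential}. The initial value $h(\vartheta_0)$ lies in the finite-dimensional image of $\Pi$. So it is a polynomial in $\xi$ of degree less than $2\kappa+2$, with smooth coefficients of size $Ce^{-\kappa\vartheta_0}$. In particular, $h$ grows polynomially on bounded time intervals. Local estimates give $|h|\le C_Le^{-\kappa\vartheta}$ on each set $\{|\xi|\le L\}$.

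Where $|\xi|\ge2\Lambda$, the function $|h|$ is a subsolution of $\partial_\vartheta-\Delta+\frac12\nabla_\xi-1$. This operator multiplies the function $e^{-\kappa\vartheta}|\xi|^{2\kappa+1+\nu}$ by $\frac{\nu-1}2-C|\xi|^{-2}$, which is positive for large $|\xi|$. The maximum principle gives the required bound for $|h|$. The Schauder estimates give the rest.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-inverse}]
Let $\|F\|_\Y\le1$. We first solve
\[
(\PP+\Theta)h'=F,\qquad h'(-\tau_0)=0 .
\]
By \eqref{kato}, Lemma \ref{lem-global} and the maximum principle, $|h'|\le Ce^{\Lambda t}W$. So $\|h'\|_\X\le C$ by the Schauder estimates.

Fix $L\ge2\Lambda$. On $\{|\xi|\le2L\}$, our space-time converges to the shrinking cylinder at the scale $\sqrt\tau$ as $\tau\to0$. For small $\tau_0$, we have on this set
\[
s^{-\nu}\approx(\lambda^2/\tau)^\nu\approx\tau^\kappa(1+|\xi|)^{2\kappa+2\nu},
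\]
with constants independent of $L$. By Lemma \ref{lem-cylinder}, there is a solution of $\PP_0h''=\Theta h'$ whose local $\X$-norm on this set is at most $C(1+|\xi|)^{1-\nu}$. We define
\[
\mathcal R_0F=h'+\chi_Lh'',\qquad\chi_L=\chi(|\xi|/L).
\]
Then $\|\mathcal R_0F\|_\X\le C$ and
\[
\PP\mathcal R_0F-F=[\PP_0,\chi_L]h''+(\PP-\PP_0)(\chi_Lh'').
\]
The first term is supported in $\{|\xi|\ge L\}$, so its $\Y$-norm is at most $CL^{1-\nu}$. For fixed $L$, the norm of the second term tends to zero with $\tau_0$, uniformly in $F$. Choosing $L$ large and then $\tau_0$ small, we get $\|\PP\mathcal R_0-1\|\le\frac12$. So $\mathcal R=\mathcal R_0(\PP\mathcal R_0)^{-1}$ has the required properties.
\end{proof}

\section{Proofs of Theorem \ref{theo-main} and Corollary \ref{cor-main}}\label{sec-final}

\begin{proof}[Proof of Theorem \ref{theo-main}]
We take $m_1=2$ and $m_2=n-4$; any other choice with $m_1,m_2\ge2$ works as well.

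\textbf{Step 1:} We solve \eqref{deturck} on the space-time $(\tilde g,\tilde\tv)$. Let $\varepsilon>0$ be small. By Theorem \ref{theo-approx}(3), there is $\rho_1>0$ with $\|\chi(\rho/\rho_1)\E\|_\Y\le\varepsilon$. The tensor $\E'=(1-\chi(\rho/\rho_1))\E$ is smooth up to $t=0$. Let $h_0=\tau\E'$, so that $\PP h_0=-\E'+\tau\PP\E'$. For small $\tau_0$, we have
\[
\|h_0\|_\X\le\varepsilon,\qquad\|\PP h_0+\E\|_\Y\le2\varepsilon .
\]
By Theorem \ref{theo-inverse} and \eqref{quadratic}, the map
\[
F\mapsto-(\PP h_0+\E)+\NN(h_0+\mathcal RF)
\]
is a contraction of the ball of radius $3\varepsilon$ in $\Y$. Its fixed point gives a solution $h=h_0+\mathcal RF$ of \eqref{deturck} with $\|h\|_\X\le C\varepsilon$. By interior regularity, $h$ is smooth for $t\ge-\tau_0/2$, and all its derivatives are bounded at the scale $\ell$. Thus $(\tilde g+h,\tilde\tv-Z)$ is a smooth Ricci flow $g(t)$ on $M$ for $t\in[-\tau_0/2,0)$, and it satisfies $|\Rm|\le C\ell^{-2}$.

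\textbf{Step 2:} We show that Theorem \ref{theo-approx}(2) also holds for $g(t)$. In case (c), $h\to0$ since $|h|\le Cs^{-\nu}$. In cases (a) and (b), $h$ subconverges smoothly to an ancient solution of $\PP h_\infty=\NN(h_\infty)$ on the limit, and $\|h_\infty\|_\X\le C\varepsilon$. If $\varepsilon$ is small, then $h_\infty=0$ by Theorem \ref{theo-liouville}.

\textbf{Step 3:} We locate the maximum of the scalar curvature. Let
\[
J=k^2\tau^{2-2/k}R,
\]
and let $p_j$ be points whose times tend to $0$. We pass to subsequences freely. If $\rho(p_j)$ is bounded below, then $J(p_j)\to0$. Otherwise, there are three cases. Note that $\lambda^2|\log\lambda|=o(\rho^k)$, since $k\ge3$.

In case (a), $u_1$ and $u_2$ are at most $C\lambda^2$. So $\zeta^k=-\tau w+o(\tau)$ and $\lambda=(1+o(1))k(|w|\tau)^{1-1/k}$. By Step 2 and \eqref{tip},
\[
\lim J(p_j)\le|w|^{2/k},
\]
with equality if and only if $p_j$ converges to the tip of the wing.

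In case (b), $|\zeta|^k\ge|P_i|=\tau+o(|\zeta|^k)$. So $\lambda\ge(1-o(1))k\tau^{1-1/k}$. Since $R_i\le1$, we get $\lim J(p_j)\le1$.

In case (c), either $u_1,u_2\ge\tau/2$ or $\rho^k\ge c\tau$. Accordingly, $\ell^2\ge\tau/2$ or $\ell^2\ge cs\tau^{2-2/k}$. In both cases, $J(p_j)\to0$.

For small $\tau$, the equations $u_1=u_2=0$ have a solution near each $k$-th root of $-\tau w$. This follows from the inverse function theorem in the variable $\tau^{-1/k}\zeta$. At these corners, $J\to|w|^{2/k}$. Since $|w|>1$, we conclude that $\max_MJ\to|w|^{2/k}$, and that every sequence of maximum points falls under case (a) and converges to the tip. After a translation in time, these are statements (1) and (2) of the theorem.
\end{proof}

Finally, we prove Corollary \ref{cor-main}.

\begin{proof}[Proof of Corollary \ref{cor-main}]
By Theorem \ref{theo-main}, the wing of angle $\theta$ is a singularity model for each $\theta\in(0,\frac\pi2)$. Wings of different angles have different asymptotic cones, so they are not homothetic. By Theorem \ref{theo-wing}, the scalar curvature tends to $1$ along the edges.
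\end{proof}

\appendix
\section{The Bryant soliton and some known results}

The Bryant soliton of dimension $m+1\ge3$ is, up to scaling, the only nonflat rotationally symmetric steady gradient Ricci soliton on $\RR^{m+1}$. It has positive curvature operator, and $R\approx f^{-1}$ and $Q\approx f$ at infinity (see \cite{Bry} and \cite[Chapter 6]{Cho}). For completeness, we derive the expansions used above.

\begin{lem}\label{lem-bryant}
The expansions \eqref{bryant} hold, and they may be differentiated.
\end{lem}

\begin{proof}
On the associated Ricci flow, the time derivative acts on functions of $f$ as $-(1-R)\frac d{df}$. So Shi's estimates at the scale $\sqrt f$ give $R^{(j)}=O(f^{-1-j})$. The identity $R=\Delta f$ and equation \eqref{error-sphere} read
\[
R=-\frac{R'}2+\frac m2(1-R)\frac{Q'}Q,\qquad Q'=1+(1-R)\Big(\frac{(Q')^2}Q-Q''\Big).
\]
The first equation gives $Q^{(j)}=O(f^{1-j})$. The second then gives $Q'=1+O(f^{-1})$, and after one more substitution, $Q'=1+f^{-1}+O(f^{-2}\log f)$. Returning to the first equation, we get $R=\frac m{2f}+O(f^{-2}\log f)$. Each of these steps may be differentiated.
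\end{proof}

In (A1)--(A5), the Ricci flow is complete and has bounded curvature on compact time intervals.

\begin{itemize}
\item[(A1)] (Perelman \cite[Corollary 11.6]{Pe}.) For each $v>0$, there are $c,C>0$ depending on $v$ and $n$ with the following property. Suppose that $\Rm\ge0$ on $[t_0-r^2,t_0]$ and $\operatorname{vol}B(p,r;g(t_0))\ge vr^n$. Then $|\Rm|\le Cr^{-2}$ on $B(p,r/4;g(t))$ for $t\in[t_0-cr^2,t_0]$.

\item[(A2)] (Perelman \cite[Theorem 10.3]{Pe}; see \cite{CTY} for the noncompact case.) There is $\delta=\delta(n)>0$ with the following property. Suppose that $|\Rm|\le r^{-2}$ on $B(p,r;g(0))$ at time $0$, and that this ball has at least $1-\delta$ times the Euclidean volume. Then $|\Rm|\le(\delta r)^{-2}$ on $B(p,\delta r;g(t))$ for $0\le t\le(\delta r)^2$.

\item[(A3)] (Hamilton \cite{H2}.) An ancient flow with $\Rm\ge0$ satisfies $\partial_tR\ge0$.

\item[(A4)] (Hamilton \cite[Section 8]{H1}.) Suppose that $\Rm\ge0$. Every time is followed by an interval on which the image of $\Rm$ is a parallel bundle of Lie subalgebras of $\Lambda^2$. If $\Rm>0$ at one time, then $\Rm>0$ at all later times.

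\item[(A5)] (Hamilton \cite{H3}.) A simply connected eternal flow with uniformly bounded, positive curvature operator, on which $R$ attains its space-time maximum, is generated by a steady gradient Ricci soliton.

\item[(A6)] (See \cite[Theorem 5.35]{MT}.) If $(M,g)$ is complete with nonnegative sectional curvature and $p_j\to\infty$, then every smooth limit of $(M,g,p_j)$ splits off a line.
\end{itemize}

\end{document}
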